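# Vizing's Theorem in Polylogarithmic Parallel Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized parallel algorithm that edge-colors every simple graph of maximum degree Δ with Δ+1 colors, in polylogarithmic depth and polynomial work. The best previous depth for unrestricted degree was $\tilde O(\sqrt n)$. The algorithm rests on a strengthening of Vizing's theorem: once Δ exceeds a fixed power of log n, every graph splits into O(log n) bipartite graphs whose maximum degrees sum to at most Δ+1.

## 1. Introduction

Vizing [V] proved that every simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$ has a proper $(\Delta+1)$-edge coloring. How fast can one be found?

Sequentially, the question is essentially settled. Bhattacharya, Carmon, Costa, Solomon and Zhang [BCCSZ], and independently Assadi [A], broke the long-standing $\tilde O(m\sqrt n)$ bound. Assadi et al. then obtained randomized time $O(m\log\Delta)$ and deterministic time $m^{1+o(1)}$ [AB1, AB2].

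The parallel question has been open since the 1980s [GHR, Problem B.9.3]. Bipartite graphs can be $\Delta$-edge-colored in NC [LPV]. For general graphs, Karloff and Shmoys [KS] reached polylogarithmic depth with $\Delta+\tilde O(\sqrt\Delta)$ colors, using randomization. With $\Delta+1$ colors and polynomial work, the main bounds are as follows.

| Source | Depth |
|---|---|
| Karloff–Shmoys [KS] | $\tilde O(\Delta^7)$ |
| Elkin–Khuzman [EK] | $\tilde O(\Delta^4)$ |
| Fineman–Mohammadi [FM] | $\tilde O(\Delta^3)$; randomized $\tilde O(\Delta^2)$ |
| Giliberti–Hajiaghayi–Yun [GHY] | $\tilde O(\min\{\Delta,\sqrt n\})$ |
| **This paper** | randomized $\log^{O(1)}n$ |

**Theorem 1.** There is a randomized PRAM algorithm with polynomial work and depth $\log^{O(1)}n$ that, with high probability, finds a proper $(\Delta+1)$-edge coloring of any simple graph. It never outputs an incorrect coloring. In particular, the problem is in RNC.

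**Theorem 2.** There is a constant $C$ such that the edges of every simple graph with $\Delta\ge\log^C n$ can be partitioned into $t=O(\log n)$ bipartite graphs $G_1,\dots,G_t$ with
$$\sum_j\Delta(G_j)\le\Delta+1 .$$
Such a partition can be found in RNC.

The number of parts is optimal up to a constant factor, because $K_n$ needs $\log_2 n$ of them. We do not optimize exponents. Whether randomness is necessary remains open.

Decompositions of this kind were known for pseudorandom graphs. Following Ferber and Jain [FJ], Ferber, Frederickson, Mao, Yepremyan and Zhu [FFMYZ] decomposed regular spectral expanders of even order and large degree into logarithmically many regular bipartite graphs. Theorem 2 makes no expansion assumption.

**Outline.** We choose $t$ random bipartitions and assign each edge to one that cuts it. Every vertex then has nearly the right degree in every class. We make the degrees exact by reassigning edges that are cut by two bipartitions, which is a flow problem.

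Inside an expander, the only obstructions are one linear equation per class, or two if the expander is bipartite. The extra color gives each vertex one unit of slack, and we spend this slack on those equations. Section 3 finds the expanders. Section 5 assigns all other edges precisely enough that the slack suffices. Section 6 completes each expander.

## 2. Conventions and tools

We may assume that $G$ is $\Delta$-regular. Indeed, take $2\Delta$ copies of $G$ and add a $(\Delta-\deg v)$-regular bipartite circulant on the copies of each vertex $v$. We also assume that $n$ is large. "Whp" means with probability at least $1-n^{-c}$ for a suitably large constant $c$.

Put $k=\Delta+1$ and $t=\lceil C_0\log n\rceil$, where $C_0$ is a large constant. Fix integers $d_j\in\{\lfloor k/t\rfloor,\lceil k/t\rceil\}$ with $\sum_j d_j=k$. We will construct

- signs $x_j:V\to\{\pm1\}$ for $j\in[t]$,
- a *class* in $[t]$ for every edge, and
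- a *token* in $[t]$ for every vertex.

Each class-$j$ edge will be cut by $x_j$, and
$$\#\{\text{class-}j\text{ edges at }v\}+\mathbf 1[\text{token}(v)=j]=d_j\qquad\text{for all }v,j. \tag{1}$$
This proves Theorem 2.

**Parameters.** We choose $\varepsilon=\log^{-a}n$, then $\mu=\log^{-a'}n$, then the constant $C$, each exponent sufficiently large in terms of the previous ones. Put $\beta=1/\lceil\Delta^{1/4}\rceil$. From now on, $\tilde O$ hides powers of $\log n$ whose exponents **do not depend on $a,a',C$**. The notation $O^*$ also hides fixed powers of $1/\mu$. Thus $\tilde O(\sqrt\varepsilon)$ can be made smaller than any fixed power of $1/t$, and $O^*(\Delta^{-c})$ smaller than any fixed power of $\mu$.

We use the following results.

**Flows and linear algebra.** A flow problem with polynomially bounded integer lower and upper bounds has an integral solution whenever it has a fractional one. Such a solution can be found in RNC, as can minimum cuts and bipartite matchings [KUW]. Rational linear systems can be solved in NC [Cs].

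**Expander decomposition [CMPS].** Given an $m$-edge graph and $\phi\in(0,1)$, one can whp partition the vertices into induced subgraphs of conductance at least $\phi$, with $\tilde O(\phi m)$ edges between parts. The work is $\tilde O(m/\phi^2)$ and the depth is $\tilde O(\phi^{-4})$.

**Matrix Bernstein [Tp].** A sum of independent mean-zero matrices of dimension at most $n$, each of norm at most $L$ and with total variance parameter $\sigma^2$, whp has norm $\tilde O(\sigma+L)$.

**Finner's inequality [Fi].** Let $Y_i\ge0$ be functions of independent variables, where each variable affects at most $r$ of the functions. Then $\mathbb E\prod_iY_i^{1/r}\le\prod_i(\mathbb EY_i)^{1/r}$.

We also use the usual scalar concentration inequalities, Cheeger's inequality, and the following estimate.

**Lemma 3.** Let the variables $\omega_v$ ($v\in V$) and $\omega_e$ ($e\in E$) be independent. For $e=uv$, let $R_e=O(1)$ be a function of $(\omega_u,\omega_v,\omega_e)$ with $\mathbb E[R_e\mid\omega_u]=\mathbb E[R_e\mid\omega_v]=0$. For any fixed $g\in\mathbb R^E$, whp $|\sum_e g_eR_e|=\tilde O(\|g\|_2)$.

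*Proof.* Order the vertices and set $Z_v=\sum_{u<v}g_{uv}R_{uv}$. These are martingale differences. Given $\omega_v$, the terms of $Z_v$ are independent with mean zero, so $\|Z_v\|_r^2=O(r)\sum_{u<v}g_{uv}^2$. Burkholder's inequality gives
$$\Big\|\sum_v Z_v\Big\|_r\le r\Big(\sum_v\|Z_v\|_r^2\Big)^{1/2}=O(r^{3/2})\|g\|_2 .$$
Take $r=\Theta(\log n)$ and apply Markov's inequality. ∎

## 3. Clusters and hubs

We will find vertex-disjoint subgraphs of $G$, called *clusters*. Their edges are *inner*, and all other edges are *outer*. Vertices in no cluster are *hubs*. Let $W$ be the set of hubs and $A_W$ the adjacency matrix of $G[W]$. Let $b(v)$ be the number of outer edges at $v$, and put $b(S)=\sum_{v\in S}b(v)$.

**Lemma 4.** In RNC we can find clusters such that $\|A_W\|\le(1-\mu)\Delta$ and every cluster $Q$ has the following properties.

- **(D1)** $b(Q)\le\varepsilon\Delta|Q|$.
- **(D2)** $\sum_{uv\in E(Q)}(f_u-f_v)^2\ge\mu\Delta\min_{c\in\mathbb R}\|f-c\|^2$ for all $f\in\mathbb R^Q$.
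- **(D3)** Either $Q$ is bipartite, or $Q$ is an induced subgraph and $\sum_{uv\in E(Q)}(f_u+f_v)^2\ge\mu\Delta\|f\|^2$ for all $f\in\mathbb R^Q$.
- **(D4)** If $Q$ is *small*, meaning $|Q|<k$, then every hub has at most $0.7\Delta$ neighbors in $Q$.

We first record some consequences. By (D1), $|Q|\ge(1-\varepsilon)\Delta$. By (D2), all inner degrees are at least $\mu\Delta/2$.

A *side* is a color class $X$ of a bipartite cluster $Q$. We have $(1-\varepsilon)\Delta|Q|/2\le|E(Q)|\le\min(\Delta|X|,|Q|^2/4)$, and hence
$$|X|\ge(1-2\varepsilon)\Delta,\qquad b(X)\le3\varepsilon\Delta|X|.$$
So small clusters are non-bipartite and induced. Since $G$ is simple, they satisfy $b(Q)\ge|Q|(k-|Q|)$.

*Proof of Lemma 4.* Put $\delta=\varepsilon/16$.

**(a) Expanders with large degrees.** We claim that any subgraph $H$ can be split into induced subgraphs of $H$ that satisfy (D2) with some $\nu=1/\mathrm{polylog}\,n$ in place of $\mu$, at a loss of at most $\delta\Delta|H|$ edges.

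Apply expander decomposition with parameter $\phi$, and trim each part $H'$ in the manner of [SW]. Let $L$ be the set of vertices of degree less than $\phi^2\Delta$ in $H'$. By a minimum cut, find $P\supseteq L$ minimizing $e(P,H'\setminus P)+\frac\phi2\mathrm{vol}(P)$, with volumes measured in $H'$. Comparison with $L$ gives $\mathrm{vol}(P)\le3\phi\Delta|H'|$.

Let $(S,S')$ partition $H'\setminus P$, with $\mathrm{vol}(S)\le\mathrm{vol}(S')$. Comparison with $P\cup S$ gives $e(S,P)\le e(S,S')+\frac\phi2\mathrm{vol}(S)$. Expansion gives $e(S,P)+e(S,S')\ge\phi\,\mathrm{vol}(S)$. Hence $e(S,S')\ge\phi^3\Delta|S|/4$.

Cheeger's inequality now gives (D2) for $H'\setminus P$ with $\nu=\phi^6/32$. Make the vertices of $P$ singletons. The total loss is $\tilde O(\phi\Delta|H|)$, so a small enough $\phi=1/\mathrm{polylog}\,n$ proves the claim.

**(b) Covering half of a set with small boundary.** Suppose $e(S,V\setminus S)\le\varepsilon\Delta|S|/8$. Apply (a) to $G[S]$, and put $\rho=\delta\nu/17$. On each part $Q$, run the power method from all standard basis vectors. This either certifies the inequality in (D3) with constant $\rho/2$, or finds $f$ with
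$$\|f\|^2=|Q|,\qquad\sum_{uv\in E(Q)}(f_u+f_v)^2\le\rho\Delta|Q| .$$

In the second case we round $f$ by sign (compare [Tr]). By (D2) applied to $|f|$, at most $16\rho|Q|/\nu$ vertices have $|f_v|<1/2$. At most $\rho\Delta|Q|$ edges join two other vertices of equal sign. So deleting at most $\delta\Delta|Q|$ edges makes $Q$ bipartite. Delete them and apply (a) again.

The final parts satisfy $\sum_Q b(Q)\le(\varepsilon/8+6\delta)\Delta|S|=\varepsilon\Delta|S|/2$. Those satisfying (D1) therefore cover at least half of $S$. We declare them clusters.

**(c) Iteration.** Start with $W=V$. Put $T=\lceil512\ln(4n)/\varepsilon^2\rceil$ and
$$K=\tfrac12(I+A_W/\Delta),\qquad f=K^T\mathbf 1,\qquad\Phi=\|f\|^2\le n,$$
where $K^T$ is the $T$-th power. Extend $f$ by zero outside $W$.

Suppose $\Phi\ge1/4$. The sequence $\langle\mathbf 1,K^i\mathbf 1\rangle$ is log-convex, so $\langle f,Kf\rangle\ge(4n)^{-1/(2T)}\Phi$. Thus $\sum_{uv\in E}(f_u-f_v)^2\le\Delta\Phi\ln(4n)/T$. For the level sets $S_\tau=\{v:f_v^2\ge\tau\}$, Cauchy–Schwarz gives
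$$\int_0^1e(S_\tau,V\setminus S_\tau)\,d\tau\le\frac{\varepsilon\Delta\Phi}{16},\qquad\text{while}\qquad\int_0^1|S_\tau|\,d\tau=\Phi .$$

The values of $\tau$ for which (b) does not apply contribute at most $\Phi/2$ to the second integral. Those below $1/(16n)$ contribute at most $\Phi/4$. So (b) applies to some $S_\tau$ with $\tau|S_\tau|\ge\Phi/(4\ln(16n))$. Apply it, and remove the new clusters from $W$.

The quantity $\Phi$ is the total weight of lazy walks of length $2T$ in $W$. The walks with midpoint $v$ have total weight $f_v^2$. Hence $\Phi$ drops by at least $\tau|S_\tau|/2=\Omega(\Phi/\log n)$. After $O(\log^2n)$ rounds we have $\|K\|^{2T}\le\Phi<1/4$, and so $\|A_W\|\le(1-\Omega(1/T))\Delta$.

**(d) Small clusters.** Simultaneously add to each small cluster $Q$ all hubs with at least $0.6\Delta$ neighbors in it, and take the induced subgraph. Neither $b(Q)$ nor $\|A_W\|$ increases. For an added vertex $w$,
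$$0.6\Delta f_w^2\le2\sum_{v\in Q,\ v\sim w}\big((f_w\pm f_v)^2+f_v^2\big).$$
Summing over $w$ shows that (D2) and (D3) survive with a constant-factor loss; for (D2), apply this to $f-c$. A cluster that is still small has gained at most $2\varepsilon\Delta$ vertices, which gives (D4). ∎

## 4. The random start

Make the following random choices.

1. Every vertex $v$ draws independent uniform signs $x_1(v),\dots,x_t(v)$.
2. Every cluster vertex with $b(v)\le2\varepsilon\Delta$ independently joins at most one of the sets $F_1,\dots,F_t$, each with probability $\beta$. Put $F=\bigcup_jF_j$. By (D1), at least half of each cluster is eligible.
3. Every edge and every hub independently draws a *label*, a uniformly random pair $\{i,j\}\subseteq[t]$. An edge is an *$\{i,j\}$-switch* if it has label $\{i,j\}$, has no endpoint in $F$, and is cut by both $x_i$ and $x_j$.
4. Each switch takes its initial class from its label by a fair coin. Each hub takes its initial token in the same way.
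5. Every other edge takes a uniformly random class $j$ among those for which $x_j$ cuts it and it has no endpoint in $F_j$. If there is no such class, it takes a uniformly random class.

We will later flip $x_j$ at some vertices of $F_j$. This is why those vertices receive no class-$j$ edges now.

Let $\omega_v$ denote the choices made by $v$. Put $q=1/\binom t2$ and $p=q/4$. Given $\omega_v$, the outcomes on the edges at $v$ are independent. If $v\notin F$, then by symmetry each of these edges has a uniformly random class, and each is an $\{i,j\}$-switch with probability $p(1-O(\beta t))$. Chernoff bounds give the following whp.

- **(R1)** The sign vectors of any two vertices differ in at least five coordinates, and each has at least two plus signs. In particular, every edge is cut by its class.
- **(R2)** Every vertex has $\tilde O(\beta\Delta)$ neighbors in $F$. For every cluster, $|F\cap Q|=\tilde O(\beta|Q|)$, and $F_j\cap Q$ contains at least $\beta|Q|/8$ vertices of each sign of $x_j$.
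- **(R3)** Let $v\notin F$, and consider either its inner edges or its outer edges, say $d$ in number. Each class has $d/t\pm\tilde O(\sqrt\Delta)$ of them. There are $pd\pm\tilde O(\beta\Delta)$ $\{i,j\}$-switches among them, split evenly between $i$ and $j$ up to $\tilde O(\sqrt\Delta)$.

For a bipartite cluster, let $s=\pm1$ indicate the two sides. Call an integer vector $z$ on $Q\setminus F$ *$\{i,j\}$-admissible* if it is orthogonal to $x_i$ and $x_j$ and, when $Q$ is bipartite, also to $s$ and $sx_ix_j$.

**Lemma 5.** Whp the following hold for every pair $\{i,j\}$.

(a) Let $z$ be $\{i,j\}$-admissible on a cluster $Q$, with $\|z\|_\infty\le\Delta^{4/5}$. In RNC we can reassign the inner $\{i,j\}$-switches of $Q$, starting from their initial classes, so that class-$i$ degrees change by $z$ and class-$j$ degrees change by $-z$.

(b) Every $\xi$ supported on $W$ satisfies $\sum(\xi_u+\xi_v)^2\ge\frac12p\mu\Delta\|\xi\|^2$, where the sum is over outer $\{i,j\}$-switches $uv$.

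*Proof.* For $\alpha\in\{\pm1\}^2$, let $U_\alpha=\{v:(x_i(v),x_j(v))=\alpha\}$. Let $B$ be a fixed vertex-indexed matrix with $\|B\|\le1-\mu$ whose rows and columns have squared norm $O^*(1/\Delta)$. Matrix Bernstein gives
$$B[U_\alpha,\cdot]^\top B[U_\alpha,\cdot]\preceq\tfrac14B^\top B+O^*(\Delta^{-1/2})I,$$
and the analogous bound for columns. Combining the two bounds, which needs no independence between them, gives
$$\|B[U_\alpha,U_{-\alpha}]\|\le\tfrac14(1-\mu)+O^*(\Delta^{-1/2}).\tag{2}$$

(a) Let $N$ have entry $(\deg_Qu\cdot\deg_Qv)^{-1/2}$ at each edge $uv$ of $Q$. Its rows and columns are indexed by the two sides if $Q$ is bipartite, and both by $Q$ otherwise. By (D2) and (D3), its second singular value is at most $1-\mu$. Subtracting the top singular component projects rows and columns, so it gives a matrix $B$ to which (2) applies.

Keep only the entries of $N[U_\alpha,U_{-\alpha}]$ whose edges have label $\{i,j\}$. By matrix Bernstein, the result is within $O^*(\Delta^{-1/2})$ of $qN[U_\alpha,U_{-\alpha}]$. Deleting the rows and columns in $F$ does not increase singular values. The resulting matrix therefore has second singular value at most $p(1-\mu)+O^*(\Delta^{-1/2})$.

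This matrix describes a bipartite graph of switches, whose vertex set we call a *cell*. By (R3), its degrees are $(1\pm O^*(\beta))\,p\deg_Qv$. So its normalized second eigenvalue is at most $1-\mu/2$, and every partition $(S,S')$ of the cell is crossed by $\Omega(p\mu^2\Delta\min(|S|,|S'|))$ switches.

The cells are the level sets in $Q\setminus F$ of $x_ix_j$, or of $(x_ix_j,sx_i)$ when $Q$ is bipartite. Hence
$$z\text{ is admissible}\iff x_iz\text{ sums to zero on every cell.}\tag{3}$$

Give each switch weight $1/2$ in class $i$. The required correction at each vertex is $O(\Delta^{4/5})$, and after multiplication by $x_i$ these corrections sum to zero on each cell. By the cut bound, they can be routed with flow at most $1/2$ per edge. This gives a fractional bipartite subgraph with the required integer degrees, and flow integrality gives an integral one.

(b) Apply (2) to $B=A_W/\Delta$ and sample the labels as above. The switches inside $W$ form a graph of adjacency norm at most $p(1-\mu)\Delta+O^*(\sqrt\Delta)$. Every hub lies on at least $p\Delta-\tilde O(\beta\Delta)$ switches. Subtracting gives the claim. ∎

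**Lemma 6.** Whp the following holds, even after flipping $x_j$ at arbitrary vertices of $F_j$ for each $j$. Let $Y$ be a cluster, a side, or the set of inner neighbors outside $F$ of a cluster vertex. Let $n_j^\pm\ge0$ be integers with total $|Y|$ such that

- $|Y|/(4t)\le n_j^++n_j^-\le4|Y|/t$ for every $j$, and
- every $v\in Y$ has some $j$ with $n_j^{x_j(v)}>0$.

Then in RNC we can assign the vertices of $Y$ to classes so that, for all $j$ and $\sigma$, exactly $n_j^\sigma$ vertices with $x_j=\sigma$ are assigned to $j$.

*Proof.* Put $r_0=\lceil\log_2(8t)\rceil$. By Chernoff bounds and (R2), any prescription of $r\le r_0$ signs is matched by at most $1.1\cdot2^{-r}|Y|$ vertices of $Y$. There are only $n^{o(1)}$ such prescriptions.

Create $n_j^\sigma$ slots of type $(j,\sigma)$. We check Hall's condition for a nonempty $S\subseteq Y$. Suppose exactly $r$ sign coordinates are constant on $S$. Then $S$ can use all slots of the other $t-r$ classes.

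- If $r=0$, all slots are available.
- If $1\le r\le r_0$, then $|S|\le0.55|Y|\le(1-4r_0/t)|Y|$.
- If $r_0<r<t$, then $|S|\le|Y|/(4t)$.
- If $r=t$, then $|S|=1$ by (R1), and the second hypothesis applies. ∎

## 5. The outer edges

Let $b_j(v)$ count the outer class-$j$ edges at $v$, and put $b_j(S)=\sum_{v\in S}b_j(v)$. Define the *imbalance*
$$D_j(Q)=\sum_{v\in Q}x_j(v)\,\big(d_j-b_j(v)\big).$$

**Proposition 7.** Whp we can, in RNC, reassign outer switches and hub tokens within their labels so that:

- **(O1)** Equation (1) holds at every hub.
- **(O2)** $|b_j(X)-b(X)/t|\le|X|/(20t)$ for every side $X$ and every $j$.
- **(O3)** $|D_j(Q)|\le\beta d_j|Q|/10$ for every cluster $Q$ and every $j$.
- **(O4)** Every small cluster $Q$ has a class $j$ with $\mathrm{dist}\big(D_j(Q),\,d_j+2d_j\mathbb Z\big)>k-|Q|$.

We treat each $j<t$ separately, changing only objects with label $\{j,t\}$. These $t-1$ problems do not interact, and class $t$ receives what is left.

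Fix $j<t$. Let $\mathcal S$ be the set of outer $\{j,t\}$-switches, and let $W_j$ be the set of hubs with label $\{j,t\}$. Define fractional class-$j$ weights by $w_e=1/2$ for $e\in\mathcal S$ and $w_h=1/2$ for $h\in W_j$. For all other outer edges and hubs, $w$ indicates whether the initial class or token is $j$.

### 5.1 A small fractional correction

**Lemma 8.** Put $\gamma=10\beta/p$. Whp there is $z\in[-\gamma,\gamma]^{\mathcal S}$, extended by zero to the other outer edges, such that
$$w_h+\sum_{e\ni h}(w_e+z_e)=d_j\quad\text{for every hub }h,$$
$$\Big|\sum_{v\in X}\ \sum_{\text{outer }e\ni v}\Big(w_e+z_e-\frac1t\Big)\Big|\le\frac{|X|}{50t^2}\quad\text{for every side }X .$$

Such a $z$ can be computed by flows. Contract each side to a node, impose the same constraints on the bipartite double cover, clear denominators, and average the two copies of each edge.

*Proof.* Define
$$\mathrm{err}(v)=\sum_{\text{outer }e\ni v}(w_e-1/t)+\mathbf 1[v\in W]\,(w_v-1/t),\qquad r=k/t-d_j .$$
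The excess at a hub $h$ is $\mathrm{err}(h)+r$, where $|r|<1$. Whp $|\mathrm{err}(h)|=\tilde O(\sqrt\Delta)$ for all hubs.

By linear programming duality, it suffices to prove
$$\langle\lambda,\mathrm{err}+r\mathbf 1_W\rangle\le\gamma\sum_{uv\in\mathcal S}|\lambda_u+\lambda_v|+\sum_X\frac{|\lambda_X|\,|X|}{50t^2}\tag{4}$$
for every $\lambda\in\mathbb R^V$ that has a constant value $\lambda_X$ on each side $X$ and vanishes on non-bipartite clusters. Both sides of (4) are additive under the decomposition $\lambda=\int_0^\infty\mathrm{sign}(\lambda)\mathbf 1[|\lambda|>\tau]\,d\tau$. We may therefore assume $\lambda\in\{0,\pm1\}^V$.

Suppose $\lambda$ is nonzero on $\ell$ sides, of total size $M$. Then $\Delta\ell\le2M$. Let $\mathcal E(f)=\sum(f_u+f_v)^2$, summed over outer edges, and let $\mathcal E_{\mathcal S}(f)$ be the same sum over $\mathcal S$.

Let $\psi$ minimize $\mathcal E$ among functions that agree with $\lambda$ outside $W$. It is unique because $\|A_W\|<\Delta$. It satisfies $|\psi|\le1$, because truncation does not increase $\mathcal E$. Put $\xi=\lambda-\psi$ and $g_{uv}=\psi_u+\psi_v$. Optimality gives
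$$\sum_{e\ni h}g_e=0\quad(h\in W),\qquad\mathcal E(\lambda)=\mathcal E(\psi)+\mathcal E(\xi).$$

The function $\psi$ depends only on the values $\lambda_X$, and not on the random start. There are at most $(2n)^\ell$ choices of these values for each $\ell$, and $\psi=0$ when $\ell=0$. So estimates about $\psi$ that fail with probability $n^{-c\ell}$, for a large constant $c$, hold simultaneously for all $\lambda$.

**Step 1: the switches carry enough energy.** Apply Finner's inequality to $Y_e=\exp(-\frac14g_e^2\mathbf 1[e\in\mathcal S])$. Each variable affects at most $\Delta$ of these, and $\mathbb EY_e\le\exp(-pg_e^2/8)$. Markov's inequality gives, with the required probability,
$$\mathcal E_{\mathcal S}(\psi)\ge\tfrac p2\,\mathcal E(\psi)-\tilde O(M).\tag{5}$$

For a hub $h$, put $\zeta_h=\sum_{e\in\mathcal S,\,e\ni h}g_e$ and $\Gamma_h=\sum_{e\ni h}g_e^2\le4\Delta$. Since the $g_e$ sum to zero at $h$,
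$$\big(\mathbb E[\zeta_h\mid\omega_h]\big)^2\le\Big(O(\beta t)\sum_{e\ni h}|g_e|\Big)^2=\tilde O(\beta^2\Delta\Gamma_h).$$
By Hoeffding's lemma, $Z_h=\zeta_h-\mathbb E[\zeta_h\mid\omega_h]$ is sub-Gaussian with variance proxy $\Gamma_h/4$. Hence $\mathbb E\exp(Z_h^2/(4\Delta))\le\exp(\Gamma_h/(8\Delta))$.

Each variable affects at most $2\Delta$ of the $Z_h$. Finner's and Markov's inequalities give $\sum_hZ_h^2\le\mathcal E(\psi)+\tilde O(\Delta^2\ell)$. Therefore
$$\|\zeta\|^2=\tilde O\big(\beta^2\Delta\,\mathcal E(\psi)+\Delta M\big).\tag{6}$$

Put $\kappa=p\mu\Delta/2$. By Lemma 5(b),
$$\mathcal E_{\mathcal S}(\lambda)=\mathcal E_{\mathcal S}(\psi)+2\langle\zeta,\xi\rangle+\mathcal E_{\mathcal S}(\xi)\ge\mathcal E_{\mathcal S}(\psi)-\tfrac2\kappa\|\zeta\|^2+\tfrac\kappa2\|\xi\|^2 .$$
Substituting (5) and (6) gives $\frac p4\mathcal E(\psi)+\frac\kappa2\|\xi\|^2\le\mathcal E_{\mathcal S}(\lambda)+O^*(M)$. Since $\mathcal E(\xi)\le2\Delta\|\xi\|^2$, we obtain
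$$\mathcal E(\psi)\le\tfrac4p\,\mathcal E_{\mathcal S}(\lambda)+O^*(M),\qquad\mathcal E(\lambda)=O^*\big(\mathcal E_{\mathcal S}(\lambda)+M\big).\tag{7}$$

**Step 2: the left side of (4).** It equals $r\sum_{h}\lambda_h+\langle\xi,\mathrm{err}\rangle+\langle\psi,\mathrm{err}\rangle$.

*First term.* We have $\Delta\sum_h\lambda_h=\sum_{\text{outer }uv}(\lambda_u+\lambda_v)-\sum_X\lambda_Xb(X)$. So this term is at most $\mathcal E(\lambda)/\Delta+3\varepsilon M$.

*Second term.* The vector $(\Delta I+A_W)\xi$ has entries $\sum_{v\sim h}(\lambda_h+\lambda_v)$, so its 1-norm is at most $2\mathcal E(\lambda)$. The Neumann series gives
$$\|(\Delta I+A_W)^{-1}\|_{1\to1}\le\Delta^{-1}\sum_{i\ge0}\min\big(1,\sqrt n(1-\mu)^i\big)=O^*(1/\Delta).$$
Thus $\langle\xi,\mathrm{err}\rangle\le\tilde O(\sqrt\Delta)\|\xi\|_1\le O^*(\Delta^{-1/2})\,\mathcal E(\lambda)$.

*Third term.* This is $\sum_eg_e(w_e-1/t)+\sum_h\psi_h(w_h-1/t)$. For $e=uv$, write
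$$w_e-1/t=a_{e,u}+a_{e,v}+R_e,\qquad a_{e,v}=\mathbb E[w_e\mid\omega_v]-1/t .$$
By symmetry among the classes, $a_{e,v}$ has mean zero and vanishes unless $v\in F$. The $R_e$ satisfy the hypothesis of Lemma 3.

The sums $\sum_{e\ni v}g_ea_{e,v}$ are independent over $v$. Only vertices with $b(v)\le2\varepsilon\Delta$ can join $F$. So these sums are bounded by $4\varepsilon\Delta$ and have total variance $\tilde O(\beta\varepsilon\Delta\,\mathcal E(\psi))$. Bernstein's inequality bounds their total, with the required probability, by
$$\tilde O\Big(\sqrt{\beta\varepsilon\Delta\ell\,\mathcal E(\psi)}+\varepsilon\Delta\ell\Big)\le\beta\,\mathcal E(\psi)+\tilde O(\varepsilon M).$$

The remainder $\sum_eg_eR_e+\sum_h\psi_h(w_h-1/t)$ is linear in $\psi$. Write $\psi=\sum_X\lambda_X\psi^X$, where $\psi^X$ is the minimizer associated with $\mathbf 1_X$. Both $\mathcal E(\psi^X)$ and $\mu\Delta\|\psi^X|_W\|^2$ are at most $\mathcal E(\mathbf 1_X)\le2b(X)$. By Lemma 3 and Hoeffding's inequality, whp the remainder for each $\psi^X$ is $\tilde O(\sqrt{b(X)})=\tilde O(\sqrt\varepsilon\,|X|)$. Its total is therefore $\tilde O(\sqrt\varepsilon\,M)$.

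Adding these bounds and using (7), the left side of (4) is at most
$$\beta\,\mathcal E(\psi)+O^*(\Delta^{-1/2})\,\mathcal E(\lambda)+\tilde O(\sqrt\varepsilon\,M)\le\frac{5\beta}p\,\mathcal E_{\mathcal S}(\lambda)+\frac M{50t^2}.$$
Since $(\lambda_u+\lambda_v)^2\le2|\lambda_u+\lambda_v|$, this proves (4). ∎

### 5.2 Randomizing the imbalance of small clusters

A small cluster has fewer than $k$ tokens, which is why it needs (O4). We obtain (O4) by adding a weak random electrical flow.

Fix $z$ from Lemma 8 and put $\eta=t^8/\Delta$. For each small cluster $Q$, draw $\theta_Q$ uniformly from $[0,1]\cap n^{-3}\mathbb Z$. These choices are independent over $Q$ and over $j$. Let $\pi$ minimize
$$\mathcal D(\pi)=\sum_{uv\in\mathcal S}(\pi_u-\pi_v)^2+\frac1{2\eta}\sum_{h\in W_j}\pi_h^2,$$
subject to $\pi=\theta_Q$ on each small cluster $Q$ and $\pi=0$ on all other clusters. The minimizer is unique, by Lemma 5(b) applied to vectors $x_j\xi$. It takes values in $[0,1]$ and is found by solving a linear system.

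Add $\eta\,x_j(u)(\pi_u-\pi_v)$ to the weight of each $uv\in\mathcal S$. This expression is symmetric in $u$ and $v$, since $x_j(u)=-x_j(v)$. Also add $x_j(h)\pi_h/2$ to $w_h$ for each $h\in W_j$.

All weights stay in $[0,1]$. By optimality of $\pi$, the total at each hub is unchanged. The total at a side $X$ changes by at most $\eta b(X)=\tilde O(\varepsilon|X|)$.

**Lemma 9.** Whp over the random start, the following holds for every small $Q$. The fractional value of $D_j(Q)$ is an affine function of $\theta_Q$ whose slope has absolute value at least $t(k-|Q|)/2$.

*Proof.* Let $\pi$ now denote the minimizer with value 1 on $Q$ and 0 on all other clusters. The absolute slope is $\eta$ times the current leaving $Q$, which is $\eta\mathcal D(\pi)$. Since $b(Q)\ge\Delta(k-|Q|)/2$, it suffices to show $\mathcal D(\pi)\ge b(Q)/t^7$. We use two facts that hold whp.

First, at least $pb(Q)/2$ edges of $\mathcal S$ leave $Q$. By Lemma 3, the number of edges leaving $Q$ with the right label and signs is $pb(Q)\pm\tilde O(\sqrt{b(Q)})$. By Bernstein's inequality, only $\tilde O(\beta b(Q)+\varepsilon\Delta)$ edges leaving $Q$ touch $F$. Both errors are negligible, as $b(Q)\ge\Delta/2$.

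Second, call an $\mathcal S$-neighbor of a hub an *exit* if it lies in $W_j$ or in a cluster other than $Q$. By (D4) and Chernoff bounds, every hub has at least $pq\Delta/10$ exits.

Let $H=\{h\in W:\pi_h\ge3/4\}$. Suppose some $h\in H$ has $\pi\ge1/2$ on at least half of its exits. Those exits lie in $W_j$, so
$$\mathcal D(\pi)\ge\frac{pq\Delta}{160\eta}\ge\varepsilon\Delta^2\ge b(Q).$$

Otherwise every $h\in H$ has at least $pq\Delta/20$ switches to vertices with $\pi<1/2$. Hence $\mathcal D(\pi)\ge pq\Delta|H|/320$. The switches from $Q$ to vertices outside $H$ also give $\mathcal D(\pi)\ge(pb(Q)/2-\Delta|H|)/16$. Together these bounds give $\mathcal D(\pi)=\Omega(p^2q\,b(Q))\ge b(Q)/t^7$. ∎

Consider the reals within distance $k-|Q|+2$ of $d_j+2d_j\mathbb Z$. They form intervals of length at most $6(k-|Q|)=O(\varepsilon\Delta)$, repeating with period $2d_j$. By Lemma 9, conditioned on everything except $\theta_Q$, the fractional $D_j(Q)$ lies in this set with probability at most $1/2$.

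So with probability at least $1-2^{-(t-1)}$ it avoids the set for some $j<t$. Whp this holds for all small clusters.

### 5.3 Rounding

For each $j<t$, round the weights on $\mathcal S$ and $W_j$ to $\{0,1\}$. We require each of the following totals to become its floor or its ceiling:

- the total at each vertex;
- the total over $X\cap\{x_j=\sigma\}$, for each sign $\sigma$ and each $X$ that is a side or a non-bipartite cluster.

This is a flow problem, because $x_j$ cuts all of $\mathcal S$. Flow runs from the source through the positive groups, positive vertices, negative vertices and negative groups to the sink. Hubs skip the group layer. A token is an arc from a positive hub to the sink, or from the source to a negative hub. The fractional weights show that the problem is feasible.

Hub totals are integers and are preserved. This gives (O1) for $j<t$, and then for $j=t$ by subtraction.

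For $j<t$, the error at a side is at most $|X|/(50t^2)+\tilde O(\varepsilon|X|)+2$. The error for $j=t$ is at most the sum of these errors. This gives (O2).

For $j<t$, rounding changes $D_j(Q)$ by less than 2 on a small cluster, which gives (O4).

Finally, $|b_j(v)-b(v)/t|$ is $\tilde O(\sqrt\Delta+\beta b(v))$ for $v\notin F$, and at most $2\varepsilon\Delta$ for $v\in F$. Hoeffding's inequality gives $|\sum_{v\in Q}x_j(v)(d_j-b(v)/t)|=\tilde O(\Delta\sqrt{|Q|})$. With (D1) and (R2), we get
$$|D_j(Q)|=\tilde O\big(\sqrt\Delta\,|Q|+\beta\varepsilon\Delta|Q|\big).$$
This gives (O3) and proves Proposition 7. ∎

## 6. The inner edges

The outer edges are now fixed. We process all clusters in parallel. Fix a cluster $Q$ and write $D_j=D_j(Q)$.

### Step 1: reduce the imbalances

A vertex of $F_j$ has no class-$j$ edge. Flipping its sign $x_j$ therefore keeps every edge cut by its class, and changes $D_j$ by exactly $\pm2d_j$. By (O3) and (R2), there are enough such vertices to achieve
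$$-d_j<D_j\le d_j\qquad\text{for all }j.$$

If $Q$ is small, (O4) now gives $\sum_j|D_j|<|Q|$. Otherwise $\sum_j|D_j|\le k\le|Q|$. In either case
$$\sum_j|D_j|\le|Q|,\quad\text{with equality only if }D_j=d_j\text{ for all }j.\tag{8}$$

### Step 2: place the tokens

Once tokens are chosen, the required inner class-$j$ degree of $v$ is
$$f_j(v)=d_j-b_j(v)-\mathbf 1[\text{token}(v)=j].$$
Note that $\sum_jf_j(v)=\deg_Qv$. We choose the tokens so that, for all $j$,
$$\langle x_j,f_j\rangle=0,\qquad\text{and also }\langle s,f_j\rangle=0\text{ if }Q\text{ is bipartite.}\tag{9}$$

*Non-bipartite $Q$.* Modulo 2,
$$\sum_jD_j\equiv k|Q|-b(Q)=|Q|+2|E(Q)|\equiv|Q|.$$
Start with $n_j=|D_j|$ and repeatedly add 2 to a smallest $n_j$ until the sum is $|Q|$. This is possible by (8), and the outcome can be computed by binary search. Every $n_j$ is at most $(1+2\varepsilon)|Q|/t$, and consequently every $n_j$ is at least $|Q|/(2t)$.

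Assign tokens by Lemma 6, with $Y=Q$ and $n_j^\pm=(n_j\pm D_j)/2$. Its second hypothesis holds if some $n_j>|D_j|$. If not, then all $D_j=d_j$ by (8), and it holds because every vertex retains a plus sign by (R1). The signs $x_j$ of the vertices with token $j$ sum to $D_j$, which gives (9).

*Bipartite $Q$, with sides $X$ and $X'$.* Round the numbers $d_j|E(Q)|/k$ up or down to integers $m_j$ with sum $|E(Q)|$. Put
$$n_j^X=d_j|X|-b_j(X)-m_j,$$
and define $n_j^{X'}$ likewise. Then $\sum_jn_j^X=|X|$. By (O2), $n_j^X=(1\pm0.1)|X|/t\ge0.8d_j$, and the same holds for $X'$.

Since $n_j^X+n_j^{X'}\equiv D_j\pmod2$, we can write $D_j=D_j^X+D_j^{X'}$, where each summand is within 1 of $D_j/2$ and has the parity of the corresponding $n_j$. Apply Lemma 6 to $X$ with the positive integers $(n_j^X\pm D_j^X)/2$, and likewise to $X'$. Then $\langle x_j,f_j\rangle=0$, and $f_j$ sums to $m_j$ on each side. This gives (9).

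### Step 3: finish the vertices of $F$

Let $v\in F\cap Q$, and let $Y$ be its set of inner neighbors outside $F$. Keep the classes of its edges to $F$. Then $v$ needs $d_j-O(\varepsilon\Delta)$ class-$j$ edges into $Y$, and these numbers sum to $|Y|$.

Apply Lemma 6, giving all slots of class $j$ the sign $-x_j(v)$. Its second hypothesis holds because sign vectors are still distinct. Reassign the edges from $v$ to $Y$ accordingly.

Do this for all $v\in F\cap Q$ at once. The edge sets involved are disjoint and contain no switches.

### Step 4: cancel the remaining errors

Let $z_j(v)$ be the current inner class-$j$ degree of $v$ minus $f_j(v)$. These vectors have the following properties.

- They vanish on $F$, and $\sum_jz_j=0$.
- $\|z_j\|_\infty=\tilde O(\beta\Delta)$, by (R2), (R3) and the bound on $b_j(v)$ in Section 5.3.
- $z_j\perp x_j$, and also $z_j\perp s$ if $Q$ is bipartite. This follows from (9), since every inner class-$j$ edge is cut by $x_j$ and, in the bipartite case, by $s$.

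We first move all errors into classes 1 and 2. Fix $j\ge3$. Call the level sets of $sx_j$ in $Q\setminus F$ *blocks*; if $Q$ is not bipartite, take $Q\setminus F$ as a single block. The vector $x_jz_j$ sums to zero on each block.

Divide each block into a $2\times2$ array of *boxes*, with rows indexed by $x_jx_1$ and columns by $x_jx_2$. Whp every box has at least $|Q|/10$ vertices. The rows are the cells of $\{j,1\}$, and the columns are the cells of $\{j,2\}$.

In each block, let $\rho$ and $-\rho$ be the two row sums of $x_jz_j$. Choose an integer vector $y_j$ such that $x_jy_j$ has box sums
$$\begin{pmatrix}\rho&0\\-\rho&0\end{pmatrix},$$
spread as evenly as possible within each box. Then $\|y_j\|_\infty=\tilde O(\beta\Delta)$. By (3), $y_j$ is $\{j,2\}$-admissible and $z_j-y_j$ is $\{j,1\}$-admissible.

We plan to transfer $y_j$ from class $j$ to class 2, and $z_j-y_j$ from class $j$ to class 1. This leaves only the errors
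$$z_1'=z_1+\sum_{j\ge3}(z_j-y_j),\qquad z_2'=z_2+\sum_{j\ge3}y_j=-z_1'.$$
By admissibility, $z_1'\perp x_1$ and $z_2'\perp x_2$. If $Q$ is not bipartite, $z_1'$ is therefore $\{1,2\}$-admissible.

If $Q$ is bipartite, we also have $z_1'\perp s$, and one condition remains. The three orthogonality relations force the four sums of $x_1z_1'$ over the cells of $\{1,2\}$ to form a checkerboard pattern. Hence $\langle sx_1x_2,z_1'\rangle=4\rho'$ for an integer $\rho'$.

On the block $sx_3=1$, take an evenly spread integer vector $y'$ such that $x_3y'$ sums to $\rho'x_1x_2$ on each box. (The value $x_1x_2$ is constant on a box.) Its row and column sums vanish, so $y'$ is admissible for both $\{3,1\}$ and $\{3,2\}$. Moreover $\langle sx_1x_2,y'\rangle=4\rho'$. Replacing $y_3$ by $y_3+y'$ therefore makes $z_1'$ admissible for $\{1,2\}$.

Now use Lemma 5(a) to carry out all planned transfers, and to transfer $z_1'$ from class 1 to class 2. Every transferred vector has entries $\tilde O(\beta\Delta)\le\Delta^{4/5}$, and each family of inner switches is used at most once. All errors vanish, so (1) holds on $Q$.

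## 7. Proofs of the theorems

**Theorem 2.** Equation (1) holds at hubs by Proposition 7 and in clusters by Section 6. Every class-$j$ edge is cut by $x_j$. So class $j$ is bipartite with maximum degree at most $d_j$, and $\sum_jd_j=\Delta+1$.

The construction uses polylogarithmically many rounds of expander decomposition with $\phi=1/\mathrm{polylog}\,n$, matrix arithmetic, sorting, and flows with polynomially bounded capacities. It is therefore in RNC. ∎

**Theorem 1.** If $\Delta<\log^Cn$, the algorithm of [KS] already has polylogarithmic depth and polynomial work. Otherwise apply Theorem 2, and color the $G_j$ in parallel by [LPV], using disjoint palettes of $\Delta(G_j)$ colors. Check the coloring in NC before returning it. ∎
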